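# The Calderón problem for fully anisotropic elasticity in the piecewise analytic class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that static displacement and traction measurements on any boundary patch determine all 21 components of a generic piecewise analytic elasticity tensor in three dimensions. There is no gauge freedom. The interfaces may be flat and unknown, and only one of the two tensors compared has to be generic. The genericity condition is explicit: the determinant of the acoustic matrix defines a nonsingular plane sextic. We also prove boundary determination to infinite order from static or dynamic data, Lipschitz stability in finite-dimensional families, and injectivity of the linearized problem for arbitrary bounded perturbations.

## 1. Introduction

Let $\mathrm{Sym}$ be the space of real symmetric $3\times3$ matrices. Let $\mathbb E$ be the 21-dimensional space of symmetric linear maps of $\mathrm{Sym}$, and $\mathbb E_+$ the positive definite ones. Write $a\odot b=\frac12(a\otimes b+b\otimes a)$. The products "$\cdot$" and "$:$" are extended *bilinearly* to complex arguments.

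Let $\Omega\subset\mathbb R^3$ be a bounded connected Lipschitz domain, and let $\Sigma\subset\partial\Omega$ be open and nonempty. A *stiffness field* is a uniformly positive $C\in L^\infty(\Omega;\mathbb E)$. Let $\mathcal U(C)$ be the space of complex $H^1$ solutions of
$$\operatorname{div}(C\varepsilon(u))=0,\qquad \varepsilon(u)=\tfrac12(\nabla u+\nabla u^T),$$
whose trace is supported in $\Sigma$. Denote the space of such traces by $H^{1/2}_{co}(\Sigma)$. The local Dirichlet-to-Neumann map is defined by $\langle\Lambda_Cu,v\rangle=\int_\Omega C\varepsilon(u):\varepsilon(v)$ for $u,v\in\mathcal U(C)$. It satisfies Alessandrini's identity
$$\langle(\Lambda_{C_1}-\Lambda_{C_2})u_1,u_2\rangle=\int_\Omega(C_1-C_2)\varepsilon(u_1):\varepsilon(u_2),\qquad u_j\in\mathcal U(C_j).\tag{1}$$

The inverse problem asks whether $\Lambda_C$ determines $C$. For conductivities, the analytic theory is due to Kohn and Vogelius [KV] and, in the anisotropic case and up to diffeomorphisms, to Lee and Uhlmann [LU]. For a variable, fully anisotropic elasticity tensor, even the determination of boundary values from $\Lambda_C$ has, to my knowledge, remained open.

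### Best previous results

* **Isotropic and transversely isotropic media.** Boundary determination was studied in [NU] for isotropic media, and in [NTU] for transversely isotropic media with known axis. Beretta, Francini and Vessella [BFV] proved Lipschitz stability for piecewise constant Lamé parameters. The recent preprints [O, DD] give uniqueness for smooth Lamé parameters from full data.
* **Full anisotropy, static data.** Cârstea, Honda and Nakamura [CHN] proved uniqueness for *piecewise constant* tensors when the measurement patch and the interfaces are *curved*. Cârstea [C] obtained *Hölder* stability in that setting.
* **Dynamic data.** De Hoop, Nakamura and Zhai [HNZ] treated piecewise analytic transversely isotropic and orthorhombic media. Ilmavirta, Salo, Schlüter and Windisch [ISSW] recovered the *boundary values* of stiffness and density for generic *pairs* of fully anisotropic media. Their exceptional set is partly non-explicit, and they leave normal derivatives for future work.
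* **The linearized static problem.** In three dimensions, Ikehata [I] recovered isotropic perturbations (2 components) of a constant isotropic tensor. Yang and Zhai [YZ] recovered transversely isotropic perturbations with known axis (5 components).

### New results

For $C\in\mathbb E$ and $\zeta\in\mathbb C^3$, define the acoustic matrix and its determinant by
$$L_C(\zeta)a=\big(C(a\odot\zeta)\big)\zeta,\qquad P_C(\zeta)=\det L_C(\zeta).$$
If $C\in\mathbb E_+$, the sextic form $P_C$ is positive on $\mathbb R^3\setminus0$.

**Definition.** A tensor $C\in\mathbb E_+$ is *regular* if $\nabla P_C\neq0$ on $\mathbb C^3\setminus0$. For a real unit vector $n$, the pair $(C,n)$ is *good* if either

* $C$ is regular, or
* $C$ is transversely isotropic, its axis is not parallel to $n$, and $P_C$ is squarefree.

Regularity is an open condition, and it fails only on a set of codimension at least two. It also holds for generic monoclinic, orthotropic, trigonal, tetragonal and cubic tensors (Section 6).

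**Theorem 1 (one plane suffices).** *Let $(C,n)$ be good and let $C'\in\mathbb E_+$ be arbitrary. If the half-space $\{x\cdot n>0\}$ has the same Dirichlet-to-Neumann map for $C$ and $C'$, then $C'=C$.*

**Theorem 2 (boundary determination and analytic uniqueness).** *Suppose that $\Sigma$ is smooth, that the stiffness fields $C_1,C_2$ are smooth up to the boundary near $\Sigma$, and that $(C_1(x),n(x))$ is good for all $x\in\Sigma$, where $n(x)$ is the normal.*

*(a) If $\Lambda_{C_1}=\Lambda_{C_2}$, then $C_1-C_2$ vanishes to infinite order on $\Sigma$.*

*(b) Let $\rho_1,\rho_2$ be bounded, uniformly positive, and smooth up to the boundary near $\Sigma$. Suppose that the equations $\rho_j\ddot u=\operatorname{div}(C_j\varepsilon(u))$, with zero initial data, have the same Dirichlet-to-Neumann map on $(0,t_*)\times\Sigma$ for some $t_*>0$. Then $C_1-C_2$ and $\rho_1-\rho_2$ vanish to infinite order on $\Sigma$.*

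*In particular, if the coefficients are real-analytic near $\overline\Omega$, they agree in $\Omega$. For this it suffices that $C_1$ be regular at one point of $\Sigma$.*

In dimension three, part (b) answers the question on normal derivatives in [ISSW]. It also proves the analytic case of the generic interior uniqueness conjecture recalled there.

We need some terminology for discontinuous fields. A *partition* is a finite family of disjoint connected open *cells* $\Omega_i\subset\Omega$ that cover $\Omega$ up to a null set. A field is *piecewise analytic* if its restriction to each $\Omega_i$ extends real-analytically to a neighbourhood of $\overline{\Omega_i}$. Such a stiffness field is *generic* if, in each $\overline{\Omega_i}$, the set where this extension is not regular has zero two-dimensional Hausdorff measure. Almost every small constant perturbation of any piecewise analytic stiffness field is generic (Section 6).

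A *window* is a set which, in suitable Cartesian coordinates, has the form
$$B=\{|x'|<r,\ |x_3-h(x')|<r\},\qquad h\in C^\infty .$$
The surface $\Gamma=B\cap\{x_3=h\}$ divides it into halves $B^\pm$, and $n(x)$ denotes the unit normal pointing into $B^+$. It is a *boundary window* if $B\cap\Omega=B^+$ and $\Gamma\subset\Sigma$.

A *chain* is a sequence of windows $B_1,\dots,B_l$, with each $B_i^+$ contained in a cell, such that $B_1$ is a boundary window and, for $i>1$, we have $B_i\subset\Omega$ and $B_i^-$ lies in the same cell as $B_{i-1}^+$. The chain *reaches* the cell containing $B_l^+$.

A piecewise analytic stiffness field $C$ is *admissible* if every cell is reached by a chain on whose surfaces $(C(x),n(x))$ is good. Here $C(x)$ is the limit from the $+$ side. For example, a piecewise constant field with regular values on a polyhedral partition is admissible.

**Theorem 3 (global uniqueness).** *Let $C_1,C_2$ be piecewise analytic stiffness fields with $\Lambda_{C_1}=\Lambda_{C_2}$. Then $C_1=C_2$ in each of the following cases.*

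*(a) The fields have a common partition, for which $C_1$ is admissible.*

*(b) The domain and the cells of the two, possibly different, partitions are subanalytic, and $C_1$ is generic.*

**Theorem 4 (Lipschitz stability).** *Fix a partition and a finite-dimensional space $\mathcal W$ of piecewise analytic fields on it. Let $\mathcal K_1,\mathcal K_2\subset\mathcal W$ be compact sets of stiffness fields. Assume that either*

*(a) every element of $\mathcal K_1$ is admissible, or*

*(b) $\mathcal W$ consists of piecewise constant fields, and every cell is reached by a chain whose surfaces are all non-planar.*

*Let $(f_i)$ be a dense sequence in $H^{1/2}_{co}(\Sigma)$. Then there are $\ell,c,c'$ such that, for all $C_1\in\mathcal K_1$ and $C_2\in\mathcal K_2$,*
$$\|C_1-C_2\|_{L^\infty}\le c\max_{i,j\le\ell}|\langle(\Lambda_{C_1}-\Lambda_{C_2})f_i,f_j\rangle|\le c'\|\Lambda_{C_1}-\Lambda_{C_2}\|.$$

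Case (b) needs no genericity. For smooth curved patches it improves the Hölder estimate of [C] to a Lipschitz estimate.

**Theorem 5 (the linearized problem).** *Let $\Sigma=\partial\Omega$, and let $C\in\mathbb E_+$ be constant with $P_C$ squarefree. Then the derivative of $\Lambda$ at $C$ is injective on all of $L^\infty(\Omega;\mathbb E)$.*

We do not claim interior uniqueness for general $C^\infty$ fields, and the constants in Theorem 4 are not explicit.

### Method

We follow the scheme of [BFV], which builds on [AV, BV]. One carries the data to an interface by unique continuation and concentrates solutions there to reach a constant-coefficient problem. One then shows that this problem determines the next material. Doing this for both the forward map and its derivative yields Lipschitz stability.

In [BFV] the constant-coefficient step uses Rongved's explicit isotropic fundamental solution. We replace that formula by a monodromy argument. Two media with the same half-space data have *commuting* Stroh matrices. All Stroh matrices act in the same way on a vector that represents a rigid motion. This vector is cyclic for a good pair, so the two matrices are equal. Algebraic geometry was used earlier for elastic waves, through the slowness surface, in [HILV, ISSW].

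## 2. The half-space problem

### 2.1 The Stroh matrix

This subsection and the next recall the classical Stroh formalism; see [T].

Fix $C\in\mathbb E_+$ and a real unit vector $n$. Let $\Xi=\{\xi\in\mathbb C^3:\xi\cdot n=0\}$. For $\xi\in\Xi$ set
$$Ta=(C(a\odot n))n,\qquad Ra=(C(a\odot\xi))n,\qquad Qa=(C(a\odot\xi))\xi .$$
Then $R^Ta=(C(a\odot n))\xi$ and $L_C(\xi+pn)=Tp^2+(R+R^T)p+Q$. Define
$$N=N_C(\xi)=\begin{pmatrix}-T^{-1}R&T^{-1}\\ R^TT^{-1}R-Q&-R^TT^{-1}\end{pmatrix},\qquad J=\begin{pmatrix}0&I\\ I&0\end{pmatrix},\qquad y_*=\begin{pmatrix}n\\0\end{pmatrix}.$$
The matrix $N$ is polynomial in $\xi$, and $JN$ is symmetric.

With $D=-i\,d/dt$, the equation
$$L_C(\xi+nD)u(t)=0\tag{2}$$
is equivalent to $Dy=Ny$, where $y=(u,b)$ and $b=(R+TD)u$. Thus $N$ is similar to the companion matrix of (2), and $\det(p-N)=P_C(\xi+pn)/\det T$. Its eigenvectors are
$$y_p=(a_p,\sigma_pn),\quad\text{where}\quad L_C(\xi+pn)a_p=0,\quad E_p=a_p\odot(\xi+pn),\quad\sigma_p=CE_p.$$

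Let $\dot N_H$ be the derivative of $N_C$ with respect to $C$ in the direction $H$, extended linearly to $H\in\mathbb E\otimes\mathbb C$.

**Lemma 6.**

*(a) $N_Cy_*=(-\xi,0)$ for every $C$. Hence $\dot N_Hy_*=0$.*

*(b) $y_q\cdot J\dot N_Hy_p=-HE_p:E_q$.*

*(c) If $L_H\equiv0$ or $\dot N_H\equiv0$, then $H=0$. If $N_{C'}\equiv N_C$, then $C'=C$.*

*Proof.* (a) Since $n\odot\xi=\xi\odot n$, we have $Rn=T\xi$ and $R^T\xi=Qn$.

(b) For $y=(a,b)$,
$$y\cdot JNy=(b-Ra)\cdot T^{-1}(b-Ra)-a\cdot Qa.$$
Differentiate with $y$ fixed, and put $d=T^{-1}(b-Ra)$ and $E(y)=a\odot\xi+d\odot n$. This gives
$$y\cdot J\dot N_Hy=-2d\cdot\dot Ra-d\cdot\dot Td-a\cdot\dot Qa=-HE(y):E(y).$$
Polarize, and note that $E(y_p)=E_p$.

(c) If $L_H\equiv0$, the quadratic form of $H$ vanishes on every $a\odot\zeta$. Since $a\odot a+b\odot b=(a+ib)\odot(a-ib)$, we get $H(a\odot a):(b\odot b)=0$ for all $a,b$. Hence $H=0$. The blocks of $N$ determine $T,R,Q$ successively, and those of $\dot N_H$ determine $\dot T,\dot R,\dot Q$. The other two claims follow. ∎

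### 2.2 The impedance tensor

Let $\xi\in\Xi$ be real and nonzero. Then $N$ is real and has no real eigenvalue. Its spectral subspace $Y_+(\xi)$ for $\operatorname{Im}p>0$ therefore has dimension three. It consists of the initial values $(u(0),b(0))$ of the solutions of (2) that decay as $t\to+\infty$.

Put $e(u)=u\odot\xi+Du\odot n$, so that $b=(Ce(u))n$. Define
$$I_k(H;u,v)=\int_0^\infty t^k\,He(u):\overline{e(v)}\,dt .$$
If $u$ is a decaying solution and $v,v'$ decay exponentially, integration by parts gives
$$I_0(C;u,v)=-i\,b(0)\cdot\overline{v(0)}.$$
If $u(0)=0$, taking $v=u$ gives $e(u)=0$, and hence $b=0$. Consequently
$$Y_+(\xi)=\{(a,iZ_C(\xi)a):a\in\mathbb C^3\}$$
for a Hermitian matrix $Z_C(\xi)$ that depends smoothly on $C$. This is the *surface impedance tensor*. The Dirichlet-to-Neumann map of the half-space is the Fourier multiplier $Z_C(\xi)$.

If $u,v$ are decaying solutions for $C,C'$ respectively, the same identity gives
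$$I_0(C-C';u,v)=(Z_C-Z_{C'})u(0)\cdot\overline{v(0)}.\tag{3}$$
Taking difference quotients, we obtain, when $u,v$ are both decaying solutions for $C$,
$$I_0(H;u,v)=\dot Z_Hu(0)\cdot\overline{v(0)}.\tag{4}$$

### 2.3 Monodromy and a cyclic vector

Assume that $P=P_C$ is squarefree. The leading coefficient of $p\mapsto P(\xi+pn)$ is the nonzero constant $P(n)$, so its discriminant is a nonzero binary form in $\xi$. Let $V\subset\Xi$ be the set where the six roots are distinct. It is the complement of finitely many complex lines. Thus it is connected and contains a real point $\xi_0$, which we fix.

The set
$$X=\{(\xi,p):\xi\in V,\ P(\xi+pn)=0\}$$
is a six-sheeted covering of $V$. Under $(\xi,p)\mapsto\xi+pn$, its connected components are dense open subsets of the irreducible components of the cone $\{P=0\}$.

The rank-one spectral projections $\pi_p$ of $N(\xi)$ are holomorphic on $X$. For fixed $\xi$ they are polynomials in $N$, so $\pi_p^TJ=J\pi_p$. Hence
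$$\pi_py=0\iff y_p\cdot Jy=0.\tag{5}$$

Consider the following two properties.

**(S)** Any two distinct roots over $\xi_0$ can be continued, along a common loop in $V$, to roots in opposite half-planes.

**(Y)** The function $\pi_py_*$ does not vanish identically on any component of $X$.

There is a simple test for (Y). At a point with $P(\zeta)=0$ and $\nabla P(\zeta)\ne0$, the kernel of $L_C(\zeta)$ is a line $\mathbb Ca$, which varies continuously along the cone. The stress $\sigma(\zeta)=C(a\odot\zeta)$ is nonzero, is defined up to a factor, and satisfies $\sigma(\zeta)\zeta=0$. Since $y_p\cdot Jy_*=n\cdot\sigma_pn$, equation (5) shows that (Y) holds if every irreducible component of the cone contains such a point with
$$n\cdot\sigma(\zeta)n\neq0.\tag{6}$$

**Lemma 7.** *Every good pair satisfies (S) and (Y).*

*Proof for regular $C$.* The curve $\mathcal C=\{P=0\}\subset\mathbb{CP}^2$ is nonsingular, so $P$ is irreducible and $X$ is connected. Since $\sum_p\pi_py_*=y_*\ne0$, property (Y) holds.

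Call two roots over $\xi\in V$ *equivalent* if, along every path in $V$ from $\xi$ to $\xi_0$, they continue to roots in the same half-plane. This is an equivalence relation, and it is preserved by continuation. Property (S) says that its classes are singletons.

Let $f(\xi,p)$ be the arithmetic mean of the class of $p$. Then $f$ is holomorphic on $X$, and $|f|\le c|\xi|$. Continuation along paths in $\mathbb C^*\xi$ shows that $f(\lambda\xi,\lambda p)=\lambda f(\xi,p)$. So $f$ is a holomorphic section of $\mathcal O_{\mathcal C}(1)$ away from finitely many points, and it is bounded near those points. By Riemann's removable singularity theorem it extends to $\mathcal C$.

Every section of $\mathcal O_{\mathcal C}(1)$ is the restriction of a linear form. This follows from the exact sequence
$$0\to\mathcal O_{\mathbb{CP}^2}(-5)\to\mathcal O_{\mathbb{CP}^2}(1)\to\mathcal O_{\mathcal C}(1)\to0$$
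and the vanishing of $H^1(\mathbb{CP}^2,\mathcal O(-5))$. Therefore $f=\alpha p+\beta(\xi)$, with $\alpha$ constant and $\beta$ linear.

Over $\xi_0$, each class lies in one half-plane, and both half-planes contain roots. So $f$ is not constant on this fibre, and $\alpha\neq0$. It follows that $f$ is injective on the fibre. Since it is constant on classes, the classes are singletons.

*Proof for transversely isotropic $C$.* Let $m$ be the unit axis. Put $z=m\cdot\zeta$ and $r^2=\zeta\cdot\zeta-z^2$. In Voigt notation,
$$P=(c_{66}r^2+c_{44}z^2)\big(c_{11}c_{44}r^4+(c_{11}c_{33}-c_{13}^2-2c_{13}c_{44})r^2z^2+c_{33}c_{44}z^4\big).$$
So $P$ is a multiple of $g_1g_2g_3$, where $g_j=z^2+k_jr^2$ and the $k_j\in\mathbb C$ are nonzero and distinct.

For real $\xi\neq0$, the polynomial $g_j(\xi+pn)$ has one root in each half-plane. Indeed, the number of roots in the upper half-plane is constant on the punctured real plane, and replacing $\xi$ by $-\xi$ negates the roots.

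The discriminant of this polynomial is
$$\delta_j(\xi)=-4k_j\big(\xi\cdot\xi+(k_j-1)(m\cdot(\xi\times n))^2\big).$$
It has two distinct zero lines, because $g_j$ has rank three. The $\delta_j$ are pairwise non-proportional, because $m$ is not parallel to $n$. For $i\ne j$, take a loop around a zero line of $\delta_i$ that is not a zero line of $\delta_j$. It swaps the roots of $g_i$ and fixes those of $g_j$. This proves (S).

For (Y), take $\zeta$ with $g_j(\zeta)=0$ and $m\cdot\zeta\neq0$. Then $\nabla P(\zeta)\neq0$. Suppose that (6) fails at every rotation of $\zeta$ about $m$. The nonzero quadratic form $\sigma=\sigma(\zeta)$ then vanishes on the circle obtained by rotating $n$ about $m$.

If $m\cdot n\ne0$, this circle lies on a unique quadratic cone, which is nondegenerate. So $\sigma$ is invertible, contradicting $\sigma\zeta=0$. If $m\cdot n=0$, then $\sigma=m\odot v$ for some $v$. The equation $\sigma\zeta=0$ reads $(v\cdot\zeta)m+(m\cdot\zeta)v=0$. It forces $v=0$, again a contradiction. ∎

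**Lemma 8.** *Assume (Y). If a polynomial matrix $M(\xi)$ commutes with $N(\xi)$ and satisfies $My_*=0$, then $M=0$.*

*Proof.* On $V$ we have $M=\sum_p\mu_p\pi_p$, where $\mu_p=\operatorname{tr}(M\pi_p)$ is holomorphic on $X$. Also $\mu_p\pi_py_*=\pi_pMy_*=0$. By (Y), $\mu_p$ vanishes on every component of $X$. ∎

The next proposition contains Theorem 1.

**Proposition 9.** *Let $(C,n)$ be good.*

*(i) If $C'\in\mathbb E_+$ and $Z_{C'}(\xi)=Z_C(\xi)$ for all real $\xi\in\Xi\setminus0$, then $C'=C$.*

*(ii) Let $k\geq0$ be an integer and $H\in\mathbb E$. If $I_k(H;u,v)=0$ for all real $\xi\in\Xi\setminus0$ and all decaying solutions $u,v$ of (2), then $H=0$.*

*Proof.* Put $M=N_{C'}-N_C$ in case (i) and $M=\dot N_H$ in case (ii). In both cases $M$ is polynomial, $JM$ is symmetric, and $My_*=0$. We claim that
$$\pi_qM\pi_p=0\qquad\text{for real }\xi\in V\text{ and }\operatorname{Im}p>0>\operatorname{Im}q.\tag{7}$$

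In case (i), both Stroh matrices preserve the same space $Y_+(\xi)$, which gives (7). In case (ii), take $u=a_pe^{ipt}$ and $v=\overline{a_q}e^{i\bar qt}$. Then
$$0=I_k(H;u,v)=k!\Big(\frac{i}{p-q}\Big)^{k+1}HE_p:E_q,$$
and (7) follows from Lemma 6(b) and (5).

By (5) and the symmetry of $JM$, equation (7) also holds with $p$ and $q$ exchanged. A holomorphic function that vanishes at the real points near $\xi_0$ vanishes near $\xi_0$. So these identities can be continued along loops in $V$. By (S), we obtain $\pi_qM\pi_p=0$ near $\xi_0$ for *all* $p\neq q$.

Thus $MN=NM$ near $\xi_0$, and hence everywhere. Lemma 8 gives $M=0$, and Lemma 6(c) finishes the proof. ∎

**Remark.** Theorem 1 is false without a hypothesis on $(C,n)$. Consider transversely isotropic tensors with axis $n=e_3$. By rotation invariance and homogeneity, $Z_C$ is determined by the Hermitian matrix $Z=Z_C(e_1)$. The reflection in $x_2$ gives $Z_{12}=Z_{23}=0$. The reflection in $x_1$, together with $Z_C(-\xi)=\overline{Z_C(\xi)}$, shows that $Z_{13}$ is imaginary. The data are therefore four continuous real functions of five elastic constants. By invariance of domain, this map is not injective on any open set.

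## 3. Reduction to the half-space

Let $C_1,C_2$ be stiffness fields and let $H\in L^\infty(\Omega;\mathbb E)$. We study the relation
$$\int_\Omega H\varepsilon(u_1):\varepsilon(u_2)=0\qquad\text{for all }u_j\in\mathcal U(C_j).\tag{O}$$
Two cases will occur. In the *nonlinear case*, $H=C_1-C_2$. In the *linear case*, $C_1=C_2$ and $H$ is arbitrary.

### 3.1 Carrying the data to a window

**Lemma 10.** *Assume (O). Suppose either that $B$ is a boundary window, or that $C_1,C_2$ are piecewise analytic on a common partition and $B$ is the last window of a chain such that $H=0$ on all previously entered cells.*

*For $v_j\in C_c^\infty(B^+\cup\Gamma;\mathbb C^3)$, put $r_j=-\operatorname{div}(C_j\varepsilon(v_j))$ in $B^+$, assumed to be in $L^2$. Then, with norms in $L^2(B^+)$,*
$$\Big|\int_{B^+}H\varepsilon(v_1):\overline{\varepsilon(v_2)}\Big|\le c\big(\|r_1\|\|\varepsilon(v_2)\|+\|\varepsilon(v_1)\|\|r_2\|+\|r_1\|\|r_2\|\big).\tag{8}$$

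*Proof.* Extend $r_j$ by zero, and let $z_j\in H_0^1(\Omega)$ solve $-\operatorname{div}(C_j\varepsilon(z_j))=r_j$. By Korn's inequality, $\|z_j\|_{H^1}\le c\|r_j\|$. For a boundary window, $v_j-z_j\in\mathcal U(C_j)$. These spaces are closed under conjugation, so (O) gives (8).

In the second case, let $U$ be the union of the previously entered cells. Then $B^-\subset U$. We may assume $B^+\cap U=\emptyset$, since otherwise $H=0$ on $B^+$. Extend $v_j$ to an element of $H_0^1(B)$. It suffices to show that, in $L^2(\Omega\setminus U)$, the strain $\varepsilon(v_j-z_j)$ is a limit of strains of elements of $\mathcal U(C_j)$. Then (O) passes to the limit and again gives (8). We drop the index $j$.

Let $F\in L^2(\Omega;\mathrm{Sym}\otimes\mathbb C)$ vanish on $U$ and satisfy $\int F:\varepsilon(u)=0$ for all $u\in\mathcal U(C)$. By the Hahn–Banach theorem, we only need to show that $\int F:\varepsilon(v-z)=0$. Define $w\in H_0^1(\Omega)$ by
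$$\int_\Omega C\varepsilon(w):\varepsilon(\phi)=\int_\Omega F:\varepsilon(\phi),\qquad\phi\in H_0^1(\Omega).$$
Both sides vanish for $\phi\in\mathcal U(C)$. The identity therefore holds for every $\phi\in H^1(\Omega)$ with trace supported in $\Sigma$.

Extend $w$ by zero outside $\Omega$. We show by induction along the chain that $w=0$ on $U$. Let $B'$ be a window preceding $B$, and suppose that $w=0$ on $B'^-$. This holds for the first window. Near a point of the surface of $B'$, the function $w$ is then a weak solution of the homogeneous elliptic system whose coefficients are the analytic continuation of $C|_{B'^+}$. Such solutions are analytic [MN], so $w$ vanishes near that point. It is also analytic in the cell containing $B'^+$, because $F=0$ there. Hence it vanishes on that cell.

In particular, $w=0$ on $B^-$ and its trace on $\Gamma$ is zero. Integration by parts in $B^+$ now gives
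$$\int F:\varepsilon(v)=\int_{B^+}C\varepsilon(w):\varepsilon(v)=\int_{B^+}w\cdot r=\int_\Omega C\varepsilon(z):\varepsilon(w)=\int F:\varepsilon(z).\qquad∎$$

### 3.2 Concentrating solutions

We use oscillating approximate solutions in the tradition of [KV].

**Lemma 11.** *Let $C_1,C_2,H$ be smooth on $B^+\cup\Gamma$, and assume (8). Suppose that the derivatives of $H$ of order less than $k$ vanish on $\Gamma$. Then, at each $x\in\Gamma$,*
$$I_k(\partial_n^kH(x);u_1,u_2)=0$$
*for every real tangent vector $\xi\ne0$ and all decaying solutions $u_j$ of (2) for the tensors $C_j(x)$.*

*Proof.* Choose Cartesian coordinates with $x=0$ and $n(x)=e_3$. Write $\Gamma$ locally as $x_3=h(x')$. Use the coordinates $(x',s)$, where $s=x_3-h(x')$, and keep Cartesian components for vectors. The Jacobian is one, and
$$\nabla=(\nabla_{x'},0)+\nu(x')\partial_s,\qquad\nu=(-\nabla h,1).$$

Fix a real $\chi\in C_c^\infty(\mathbb R^2)$ supported near $0$. Let $\mathcal S$ be the space of smooth vector functions $A(x',t)$, $t\ge0$, that vanish for $x'\notin\operatorname{supp}\chi$ and decrease rapidly in $t$ together with all derivatives.

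Let $C$ be either $C_1$ or $C_2$. For $A\in\mathcal S$ and large $\tau$, Taylor expansion of $C$ in $s=t/\tau$ gives
$$-\operatorname{div}\Big(C\varepsilon\big(e^{i\tau\xi\cdot x'}A(x',\tau s)\big)\Big)=\tau^2e^{i\tau\xi\cdot x'}\Big[\sum_{i=0}^{\ell}\tau^{-i}\mathcal L_iA+O\big(\tau^{-\ell-1}(1+t)^{-\infty}\big)\Big]_{t=\tau s}.$$
The differential operators $\mathcal L_i$ have coefficients that are smooth in $x'$ and polynomial in $t$, so they preserve $\mathcal S$. The leading operator is $\mathcal L_0=L_{C(x',0)}(\xi+\nu(x')D)$.

The map $\mathcal L_0:\mathcal S\to\mathcal S$ is onto. To see this, extend the right-hand side to a Schwartz function of $t\in\mathbb R$, smoothly in $x'$ and with the same support in $x'$. Then apply the Fourier multiplier $L_{C(x',0)}(\xi+p\nu)^{-1}$. This multiplier is bounded with all its derivatives for real $p$.

Extend the given decaying solution at $x'=0$ to a smooth family $u(x',t)$ of decaying solutions of $\mathcal L_0u=0$. To do so, apply to its initial value the Riesz projection for $\operatorname{Im}p>0$ of the first-order system at $x'$. Put $A_0=\chi u$, and solve successively
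$$\mathcal L_0A_j=-\sum_{i=1}^j\mathcal L_iA_{j-i},\qquad A_j\in\mathcal S.$$
Take $\ell=k+1$ and a cutoff $\vartheta$ with small support, equal to one near $0$. Set
$$v=\tau^{-1/2}\vartheta(s)e^{i\tau\xi\cdot x'}\sum_{j=0}^{\ell}\tau^{-j}A_j(x',\tau s).\tag{9}$$
Then $\|r\|=O(\tau^{-\ell})$ and $\|\varepsilon(v)\|=O(1)$. More precisely,
$$\varepsilon(v)=i\tau^{1/2}e^{i\tau\xi\cdot x'}\big[\chi\,e(u)+O(\tau^{-1}(1+t)^{-\infty})\big]_{t=\tau s},$$
where $e(u)=u\odot\xi+Du\odot\nu$.

Write $H=s^kH_k(x')+O(s^{k+1})$. Insert the two functions (9) in (8), multiply by $\tau^k$, and let $\tau\to\infty$. We obtain
$$\int\chi(x')^2\int_0^\infty t^kH_k(x')e(u_1):\overline{e(u_2)}\,dt\,dx'=0.$$
The inner integral is continuous in $x'$ and does not depend on $\chi$. So it vanishes at $x'=0$. ∎

**Corollary 12.** *Let $C_1,C_2,H$ be smooth on $B^+\cup\Gamma$ and satisfy (8), in the nonlinear or the linear case. If $(C_1(x),n(x))$ is good on $\Gamma$, then $H$ vanishes to infinite order on $\Gamma$.*

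*Proof.* In the nonlinear case, Lemma 11 with $k=0$, identity (3) and Proposition 9(i) give $C_1=C_2$ on $\Gamma$. So in both cases the frozen tensors agree. Lemma 11 and Proposition 9(ii) now give $\partial_n^kH=0$ on $\Gamma$, by induction on $k$. ∎

### 3.3 Constant tensors and curved windows

The nonlinear case of the next lemma is due to [CHN]. We adapt their idea so that it also covers the derivative.

**Lemma 13.** *Let $C_1,C_2,H$ be constant on $B^+$ and satisfy (8), in the nonlinear or the linear case. If $\Gamma$ is not planar, then $H=0$ on $B^+$.*

*Proof.* For $C\in\mathbb E_+$ and orthonormal real $\xi,n$, put
$$\Phi(t)=\frac1{2\pi}\int_{\mathbb R}L_C(\xi+pn)^{-1}e^{ipt}\,dp.$$
This matrix function is continuous, decays at both ends, and satisfies $L_C(\xi+nD)\Phi=\delta I$. Hence $b=(R+TD)\Phi$ satisfies $-i(b(0+)-b(0-))=I$.

The initial values of the solutions that decay at $-\infty$ form the space $\overline{Y_+}$. Thus $b(0+)=iZ_C\Phi(0)$ and $b(0-)=-i\overline{Z_C}\Phi(0)$. Substituting $p=\tan\theta$, we find
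$$(Z_C+\overline{Z_C})^{-1}=\Phi(0)=\frac1{4\pi}\mathcal F(L_C^{-1})(\xi\times n).\tag{10}$$
Here $\mathcal Fg(\omega)$ is the Funk transform, that is, the integral of $g$ over the great circle $\omega^\perp\cap S^2$.

Put $g=L_{C_1}^{-1}-L_{C_2}^{-1}$ in the nonlinear case and $g=L_{C_1}^{-1}L_HL_{C_1}^{-1}$ in the linear case. Apply Lemma 11 with $k=0$. By (3) and (10), or by (4) and the derivative of (10), we get $\mathcal Fg(\omega)=0$ whenever $\omega\perp n(x)$ for some $x\in\Gamma$.

Choose two non-parallel normals $n_0,n_1$ of the connected surface $\Gamma$. By the intermediate value theorem, $\mathcal Fg$ vanishes on the nonempty open set $\{\omega\cdot n_0>0>\omega\cdot n_1\}$. It is real-analytic, because $g$ is, so it vanishes identically. The Funk transform is injective on even smooth functions [He]. Hence $g=0$, so $L_H=0$, and $H=0$ by Lemma 6(c). ∎

## 4. Proofs of Theorems 2, 3 and 4

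**Proof of Theorem 2.** Every point of $\Sigma$ lies in a boundary window. Part (a) therefore follows from (1), Lemma 10 and Corollary 12.

For (b), denote time by $x_0$, and put $H=C_1-C_2$ and $\varrho=\rho_1-\rho_2$. Integration by parts gives the dynamic form of (1):
$$\int_0^{t_*}\!\!\int_\Omega\Big(H\varepsilon(w_1):\overline{\varepsilon(w_2)}-\varrho\,\partial_0w_1\cdot\overline{\partial_0w_2}\Big)=0.\tag{11}$$
Here $w_j$ solves the $j$-th wave equation with boundary values in $C_c^\infty((0,t_*)\times\Sigma)$. The solution $w_1$ has zero initial data, and $w_2$ has zero final data.

Repeat construction (9) with $x_0$ as a parameter and $A_0=\varphi(x_0)\chi(x')u$, where $\varphi\in C_c^\infty(0,t_*)$ is real. The term $\rho\,\partial_0^2$ changes only the operators $\mathcal L_i$ with $i\geq2$. All amplitudes can be taken to vanish for $x_0\notin\operatorname{supp}\varphi$. The residual is again $O(\tau^{-k-1})$ in $L^2$. By the energy estimate, there are exact solutions $w_j$ as above that differ from these functions by $O(\tau^{-k-1})$ in the energy norm.

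Suppose inductively that $H=s^kH_k+O(s^{k+1})$ and, if $k\geq2$, that $\varrho=s^{k-2}\varrho_{k-2}+O(s^{k-1})$. Multiply (11) by $\tau^k$, let $\tau\to\infty$, and localize with $\chi$. At each point of $\Sigma$ this gives
$$\|\varphi\|_{L^2}^2\,I_k(H_k;u_1,u_2)=\|\varphi'\|_{L^2}^2\,\varrho_{k-2}\int_0^\infty t^{k-2}u_1\cdot\overline{u_2}\,dt,$$
where the right side is replaced by zero for $k<2$.

The ratio $\|\varphi'\|/\|\varphi\|$ can be varied, so both sides vanish. As in Corollary 12, the left side gives $H_k=0$. For $k\geq2$ the frozen tensors are already known to agree, so we may take $u_1=u_2\ne0$ and conclude that $\varrho_{k-2}=0$. This closes the induction.

The final assertions follow by analytic continuation. If $C_1$ is regular at one point of $\Sigma$, shrink $\Sigma$ to a neighbourhood on which it is regular. ∎

Theorems 3 and 4 rest on the following statement.

**Proposition 14.** *Let $C_1,C_2,H$ be piecewise analytic on a common partition and satisfy (O), in the nonlinear or the linear case. Assume either that $C_1$ is admissible, or that all three fields are piecewise constant and every cell is reached by a chain with non-planar surfaces. Then $H=0$.*

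*Proof.* Follow a chain of the required kind to a given cell. Suppose that $H=0$ on the cells entered so far. Lemma 10 gives (8) in the next window. By Corollary 12 and analyticity, or by Lemma 13, $H$ vanishes on the next cell. ∎

**Proof of Theorem 3.** Part (a) follows from (1) and Proposition 14.

For (b), we pass to a common refinement, as in [CHN]. The connected components of the intersections of cells of the two partitions are subanalytic and finite in number. They form a common partition, for which $C_1$ is still generic. We show that every cell is reached by a chain.

Take a locally finite triangulation of $\mathbb R^3$, compatible with $\Omega$ and the cells, whose open simplices are analytic submanifolds [KS, Prop. 8.2.5]. Each point of a two-dimensional simplex lies in arbitrarily small windows, each half of which lies in a cell or outside $\overline\Omega$. The set $\Sigma$ contains such a point. Since $\Omega$ is Lipschitz, this gives a boundary window, so at least one cell is reached.

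Let $S$ be the one-skeleton. Then $\Omega\setminus S$ is connected. Consider the union of the closures of the cells that are reached, and the union of the closures of the other cells. These two closed sets cover $\Omega\setminus S$. They are disjoint there, because a common point would give a window from a reached cell into an unreached one. Hence every cell is reached.

By genericity, the surface of each window contains a point at which the limit of $C_1$ from the $+$ side is regular. Shrinking the windows around these points shows that $C_1$ is admissible. Now apply (a). ∎

**Proof of Theorem 4.** We use a compactness version of the finite-dimensional principle of [BV, BFV]; for finitely many measurements compare [AS].

The second inequality is immediate. Suppose that the first fails with $c=\ell$ for every $\ell$. Then there are distinct fields $C_1^\ell\in\mathcal K_1$ and $C_2^\ell\in\mathcal K_2$ with
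$$\max_{i,j\le\ell}|\langle(\Lambda_{C_1^\ell}-\Lambda_{C_2^\ell})f_i,f_j\rangle|<\ell^{-1}\|C_1^\ell-C_2^\ell\|_{L^\infty}.$$
Along a subsequence, $C_j^\ell\to C_j\in\mathcal K_j$ and
$$\frac{C_1^\ell-C_2^\ell}{\|C_1^\ell-C_2^\ell\|_{L^\infty}}\to H\in\mathcal W,\qquad\|H\|_{L^\infty}=1.$$
Solutions with fixed boundary values converge in $H^1$ when the coefficients converge in $L^\infty$. By (1) and the density of $(f_i)$, the triple $(C_1,C_2,H)$ satisfies (O).

If $C_1=C_2$, this is the linear case. Otherwise $H$ is a nonzero multiple of $C_1-C_2$, and after rescaling this is the nonlinear case. In both cases Proposition 14 gives $H=0$, a contradiction. ∎

## 5. Proof of Theorem 5

By (1), a field $H$ lies in the kernel of the derivative exactly when (O) holds with $C_1=C_2=C$. Put $\widehat H(\eta)=\int_\Omega H(x)e^{-i\eta\cdot x}dx$.

Since $P_C$ is squarefree, each irreducible component of $\{P_C=0\}$ contains a point $\zeta_i$ with $\nabla P_C(\zeta_i)\ne0$. The stresses $\sigma(\zeta_i)$ are nonzero. So (6) holds at all these points for a dense set of real unit vectors $n$. Fix such an $n$; then (Y) holds.

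Let $\xi\in V$, let $p\neq q$ be roots over $\xi$, and let $\lambda\in\mathbb C^*$. The functions
$$a_pe^{i\lambda(\xi+pn)\cdot x},\qquad a_qe^{-i\lambda(\xi+qn)\cdot x}$$
belong to $\mathcal U(C)$. Given a real $\kappa\neq0$, choose $\lambda=\kappa/(q-p)$. Then (O) becomes
$$\widehat H(\kappa n)E_p:E_q=0.$$
This holds for all $\xi\in V$ and all $p\neq q$. By Lemma 6(b) and (5), the matrix $\dot N_{\widehat H(\kappa n)}$ commutes with $N$. Lemmas 8 and 6 give $\widehat H(\kappa n)=0$. The points $\kappa n$ are dense in $\mathbb R^3$ and $\widehat H$ is continuous, so $H=0$. ∎

## 6. Genericity

A tensor is regular exactly when the resultant of the three partial derivatives of $P_C$ is nonzero. This resultant is a polynomial in the 21 elastic constants, so regularity is an open condition.

**Proposition 15.**

*(a) The non-regular tensors form a semialgebraic subset of $\mathbb E_+$ of dimension at most 19.*

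*(b) Let $C$ be any piecewise analytic stiffness field. Then $C+C_0$ is generic for almost every small constant $C_0\in\mathbb E$.*

*(c) For a cubic tensor in $\mathbb E_+$, put $\mu=c_{44}$, $b=c_{12}+c_{44}$ and $\kappa=c_{11}-c_{12}-2c_{44}$. The tensor is regular if*
$$\kappa\,b\,\big(\kappa^2+3(b+\mu)\kappa+8\mu b\big)\neq0.$$

For example, $(c_{11},c_{12},c_{44})=(4,1,1)$ is regular. The linear spaces of monoclinic, orthotropic, trigonal and tetragonal tensors each contain a rotated copy of this tensor. So the resultant does not vanish identically on any of these spaces, and their generic positive elements are regular.

*Proof.* (a) Regard $C$ as the linear functional $EF\mapsto CE:F$ on the symmetric square $S^2(\mathrm{Sym}\otimes\mathbb C)$. Write $W_\zeta=\mathbb C^3\odot\zeta$. This space has dimension three. If $a$ and $\zeta$ are not parallel, then $W_a\cap W_\zeta=\mathbb C\,a\odot\zeta$.

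Suppose that $\nabla P_C(\zeta)=0$ with $\zeta\ne0$. Then $P_C(\zeta)=0$ by Euler's identity. If $\ker L_C(\zeta)=\mathbb Ca$, the adjugate of $L_C(\zeta)$ is a nonzero multiple of $a\otimes a$. In that case $\nabla P_C(\zeta)=0$ means that $C(a\odot\zeta):(a\odot\eta)=0$ for all $\eta$. Hence $C$ annihilates a subspace $\mathcal T$ of one of the following three types. Dimensions in the table are complex.

| Case | $\mathcal T$ | $\dim\mathcal T$ | Parameters | Their dimension $d$ |
|---|---|---|---|---|
| The kernel contains a plane $K$ | $\operatorname{span}\,(K\odot\zeta)W_\zeta$ | 5 | $K,[\zeta]$ | 4 |
| The kernel is $\mathbb Ca$, $a\nparallel\zeta$ | $(a\odot\zeta)(W_a+W_\zeta)$ | 5 | $[a],[\zeta]$ | 4 |
| The kernel is $\mathbb C\zeta$ | $(\zeta\odot\zeta)W_\zeta$ | 3 | $[\zeta]$ | 2 |

We claim that $\mathcal T\cap\overline{\mathcal T}=0$ whenever some $C\in\mathbb E_+$ annihilates $\mathcal T$.

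In the first case, $\zeta$ is not parallel to $\bar\zeta$, since $P_C$ has no nonzero real zeros. So $\mathcal T\cap\overline{\mathcal T}$ lies in $S^2(W_\zeta\cap W_{\bar\zeta})=\mathbb C(\zeta\odot\bar\zeta)^2$. A positive tensor does not annihilate this square of a nonzero real matrix.

In the other two cases, $\mathcal T=EW$ with $0\ne E\in W$. By unique factorization, a nonzero element of $\mathcal T\cap\overline{\mathcal T}$ would force $\bar E\in W$. Then $CE:\bar E=0$, which is impossible. This proves the claim.

For each parameter value that occurs, the real tensors annihilating $\mathcal T$ therefore form a subspace of real codimension $2\dim\mathcal T=2d+2$. The semialgebraic set of pairs (positive tensor, parameter) thus has real dimension at most $2d+21-(2d+2)=19$. Projecting to $\mathbb E_+$ proves (a).

(b) By (a), the non-regular set is a finite union of smooth manifolds of codimension at least two. On a neighbourhood of each closed cell, the map $(x,C_0)\mapsto C(x)+C_0$ is a submersion. By the parametric transversality theorem, for almost every $C_0$ the map $x\mapsto C(x)+C_0$ is transverse to all these manifolds. Their preimages then have dimension at most one.

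(c) Here $L_C(\zeta)=\mu(\zeta\cdot\zeta)I+b\,\zeta\otimes\zeta+\kappa\operatorname{diag}(\zeta_i^2)$. Put $z_i=\zeta_i^2$ and $s=z_1+z_2+z_3$. Then
$$P_C=F(z)=\alpha s^3+\beta s(z_1z_2+z_2z_3+z_3z_1)+\gamma z_1z_2z_3,$$
where
$$\alpha=\mu^2(\kappa+b+\mu),\qquad\beta=\mu\kappa(\kappa+2b),\qquad\gamma=\kappa^2(\kappa+3b).$$
Positivity gives $\kappa+2b=c_{11}+c_{12}>0$ and $\kappa+3b=c_{11}+2c_{12}+c_{44}>0$. So $\beta\gamma\neq0$.

At a singular point we have $F=0$ and $z_i\partial_iF=0$ for all $i$. The nonzero $z_i$ cannot all be equal, since $\zeta$ would then be a multiple of a real vector. For $\{i,j,k\}=\{1,2,3\}$,
$$\partial_iF-\partial_jF=(z_j-z_i)(\beta s+\gamma z_k).$$

Suppose that one coordinate vanishes, say $z_3=0$. Then $z_1,z_2$ are nonzero and distinct, so $s=0$. This gives $\partial_1F=\beta z_1z_2\neq0$, a contradiction.

Suppose that no coordinate vanishes. At least two of the three pairs of coordinates are unequal, so two coordinates equal $-\beta s/\gamma$. In particular $s\ne0$, and we normalize $s=1$. Substitution gives
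$$\gamma^2F=\alpha\gamma^2-\beta^2(\beta+\gamma)=-\mu^2\kappa^3b^2\big(\kappa^2+3(b+\mu)\kappa+8\mu b\big)\neq0,$$
again a contradiction. ∎
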